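\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\cO{\mathcal{O}}
\def\cJ{\mathcal{J}}
\def\cV{\mathcal{V}}
\def\cP{\mathcal{P}}
\def\Q{\mathbb{Q}}

\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{qu}[lemm]{Question}

\begin{document}
\title[Very ampleness and large fundamental groups]{Effective very ampleness on varieties with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $2K_X+(2n+4)L$ is very ample for every ample divisor $L$ on a smooth projective $n$-fold with large algebraic fundamental group. For $L=K_X$ we obtain a sublinear bound, which gives Fujita's very ampleness conjecture for these canonical bundles in all large dimensions. As an application, $12K_X$ is very ample on every smooth compact ball quotient, whatever its dimension.
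\end{abstract}
\maketitle

\section{Introduction}
All varieties below are complex. Let $L$ be an ample divisor on a smooth projective variety $X$ of dimension $n$. Fujita conjectured that $K_X+mL$ is free for $m\geq n+1$ and very ample for $m\geq n+2$. The classical results towards very ampleness are the following.

\begin{theo}\label{known}
\begin{itemize}
\item[(1)] The divisor $2K_X+mL$ is very ample for $m\geq 2+\binom{3n+1}{n}$.
\item[(2)] If $B$ is ample and free, then $K_X+(n+2)B$ is very ample.
\end{itemize}
\end{theo}

\begin{rema}
\begin{itemize}
\item[(1)] The first bound is from \cite{D2} and refines \cite{D1} and \cite{S}. The second comes from Castelnuovo--Mumford regularity (see \cite[\S 1.8]{L}), and is used together with a freeness theorem such as those of \cite{AS}, \cite{H} or \cite{GL}. For $L=K_X$, even the optimal freeness bound leads in this way to a multiple of $K_X$ which is quadratic in $n$.
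\item[(2)] Linear systems on varieties with large fundamental group, and on ball quotients in particular, were studied in \cite{K1}. Much better bounds hold after passing to a sufficiently large \'etale cover, or when the injectivity radius is large (see \cite{HT}, \cite{Y} and \cite{DD}).
\end{itemize}
\end{rema}

One would like a linear bound on $X$ itself. The known obstacle is that log canonical centers separate points but not tangent vectors. We remove this obstacle when the fundamental group is large.

\begin{theo}\label{main}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ with large algebraic fundamental group.
\begin{itemize}
\item[(1)] If $L$ is an ample divisor, then $2K_X+mL$ is very ample for all $m\geq 2n+4$.
\item[(2)] If $K_X$ is ample, then $mK_X$ is very ample for all
$$m\geq \min\Big\{2n+6,\ \frac{8n}{\sqrt{\log n}}+4\sqrt n+2\Big\}.$$
In particular, Fujita's very ampleness conjecture holds for $L=K_X$ when $n$ is large; $n\geq 10^{29}$ suffices.
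\item[(3)] If the universal cover of $X$ is the unit ball, then $mK_X$ is very ample for all $m\geq 12$.
\end{itemize}
\end{theo}

Statement (3) is an analogue of the theorem of Lefschetz on abelian varieties: the bound depends neither on the lattice nor on the dimension. We do not prove Fujita's conjecture for an arbitrary $L$, since (1), like Theorem \ref{known}(1), involves two copies of $K_X$.

\begin{rema}
The main new step is Proposition \ref{trace}, in which we take traces of products of two adjoint sections on an \'etale cover. Related constructions are the Poincar\'e series of \cite{K1} and the continuous global generation of \cite{PP}.

We also need Proposition \ref{variational}, for whose method no originality is claimed. It minimizes a local version of the exponential functional of \cite{HL} and \cite{BLXZ}. As far as I recall, this is how the proof of Fujita's freeness conjecture announced in \cite{O} proceeds. I quote that preprint from memory, and the relative statement needed here is proved in full.
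\end{rema}

\section{Preliminaries}
\subsection{Notations}
Let $X$ be a smooth projective variety of dimension $n$. It has \textit{large algebraic fundamental group} if, for every subvariety $V$ of positive dimension with normalization $V^\nu$, the image of $\widehat\pi_1(V^\nu)\to\widehat\pi_1(X)$ is infinite. This holds if the Albanese morphism is finite, or if $\pi_1(X)$ is residually finite and the universal cover is Stein.

We write $\epsilon(L;x)$ for the Seshadri constant. For an effective $\Q$-divisor $D$, the multiplier ideal is $\cJ(D)$ and its zero locus is $\Nklt(X,D)$. We use the standard properties of these objects from \cite{L}.

If $(X,D)$ is lc at $x$, its \textit{minimal center} at $x$ is the smallest lc center through $x$; by convention it is $X$ if the pair is klt at $x$. We denote by $b_x(D)$ the log canonical threshold of the maximal ideal $\mathfrak m_x$ with respect to $(X,D)$. Thus $b_x(0)=n$.

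For $L$ ample and $0\leq r<n$, we set
$$\tau_r(L,x):=\inf\left\{t\ \left|\ \begin{array}{l}\text{there is an effective } D\sim_\Q tL \text{ such that}\\ x\in\Nklt(X,D) \text{ and } \dim_x\Nklt(X,D)\leq r\end{array}\right.\right\},$$
and $\tau_n(L,x):=0$.

\subsection{Some useful results}
The fundamental group will be used only through the main theorem of \cite{DD}.

\begin{theo}\label{seshadri}
Assume that $X$ has large algebraic fundamental group. Let $L$ be ample and let $s>0$. Then there is a finite \'etale cover $\pi:Y\to X$ such that $\epsilon(\pi^*L;y)>s$ for all $y\in Y$.
\end{theo}

Next come tie breaking and Kawamata's subadjunction (see \cite{Ka} and \cite[\S\S 8.6, 8.7]{K2}).

\begin{theo}\label{tie}
Let $L$ be ample and let $D\sim_\Q tL$ be effective. Assume that $(X,D)$ is lc but not klt at $x$, with minimal center $Z$. Let $t'>t$ be rational.
\begin{itemize}
\item[(1)] There is an effective $D'\sim_\Q t'L$ such that, over a neighborhood of $x$, the pair $(X,D')$ is lc and has exactly one lc place, whose center is $Z$. In particular, $\tau_{\dim Z}(L,x)\leq t$.
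\item[(2)] We have $(K_X+t'L)|_{Z^\nu}\sim_\Q K_{Z^\nu}+\Delta_Z$ with $\Delta_Z$ effective.
\end{itemize}
\end{theo}

We also use Helmke's results \cite[\S\S 3, 4]{H}, written in additive form (see also \cite{GL}).

\begin{theo}\label{helmke}
Let $L$ be ample and let $D\sim_\Q tL$ be effective. Assume that $(X,D)$ is lc at $x$, with minimal center $Z$ of dimension $d\geq1$.
\begin{itemize}
\item[(1)] We have $b_x(D)\leq d$ and $\mult_xZ\leq\binom{n-1}{d-1}$.
\item[(2)] If $\alpha>0$ and $L^d\cdot Z>\alpha^d\mult_xZ$, then there is an effective $D'\sim_\Q t'L$ with $t'\geq t$ such that $(X,D')$ is lc at $x$, its minimal center is strictly contained in $Z$, and
$$0\leq b_x(D')\leq b_x(D)-\alpha(t'-t).$$
\end{itemize}
\end{theo}

The last result of this section lowers the dimension of a center by any amount in a single step.

\begin{prop}\label{variational}
Let $Z$ be a projective variety of dimension $d$, let $L$ be an ample $\Q$-Cartier divisor on $Z$, and let $U\subset Z$ be an open neighborhood of a point $x$. Let $(E,\Delta)$ be a klt pair with a surjective projective morphism $f:E\to U$. Fix $0\leq r<d$ and assume that
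$$L^j\cdot V>(d+1)^j$$
for every subvariety $V\ni x$ of dimension $j>r$. Then there is an effective $\Q$-Cartier divisor $G\sim_\Q L$ such that $f(\Nklt(E,\Delta+f^*G))$ contains $x$ and has dimension at most $r$ at $x$.
\end{prop}

\begin{proof}
Choose an integer $\ell$ such that $H=\ell L$ is very ample. Put $R_k=H^0(Z,kH)$ and $N_k=\dim R_k$. For $z\in U$, let $\cV_z$ be the set of quasi-monomial valuations of $\mathbb C(E)$, the trivial one included, whose center on $E$ meets $f^{-1}(z)$. For $v\in\cV_z$, let $Z(v)\ni z$ be the closure in $Z$ of the image of the center, and let $A(v)$ be the log discrepancy with respect to $(E,\Delta)$. For a basis $s=(s_i)$ of $R_k$, define
$$\Phi_k(s,v)=A(v)+\log\Big(\frac1{N_k}\sum_i\exp\Big(-\frac{v(s_i)}{k\ell}\Big)\Big),\qquad \Psi_k=\inf_{s,\ v\in\cV_x}\Phi_k(s,v).$$
The trivial valuation gives $\Psi_k\leq0$.

\medskip
\textit{Step 1. The sequence $\Psi_k$ is bounded, and each infimum is attained.}

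Let $\overline E\to Z$ be a smooth projective compactification of a log resolution of $(E,\Delta)$. Since the pair is klt, $A(v)$ is at least a fixed positive multiple of $A_{\overline E}(v)$. The multiplicities on $\overline E$ of nonzero elements of $R_h$ are $O(h)$. Hence Izumi's inequality gives a constant $C$ such that $v(\sigma)\leq ChA(v)$ for all $v\in\cV_x$ and $0\neq\sigma\in R_h$.

Take $h=\lfloor k/(1+CA(v))\rfloor$ and multiply $R_h$ by a section of $(k-h)H$ which does not vanish at $x$. We get a subspace of $R_k$ of dimension $N_h$ whose nonzero elements have value at most $k$. So every basis of $R_k$ has at least $N_h$ members of value at most $k$. Therefore
\begin{equation}\label{coercive}
\Phi_k(s,v)\geq A(v)-d\log(1+A(v))-C'
\end{equation}
with $C'$ independent of $k$, $s$ and $v$. This proves boundedness.

Given $s$, take a log resolution of $\Delta$ and of the divisors of the $s_i$. Retracting $v$ to a monomial valuation on this model preserves the numbers $v(s_i)$, does not increase $A(v)$, and can only enlarge the center. So it suffices to minimize over the finitely many closed cones attached to the strata which meet the fiber over $x$. On each cone, $A(v)$ and the $v(s_i)$ are linear forms, and the minimum exists by (\ref{coercive}). By noetherian induction on the variety of bases of $R_k$, the resolutions can be chosen in finitely many smooth families. Then only finitely many systems of linear forms occur, so $\Psi_k$ is attained.

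\medskip
\textit{Step 2. Weighted bases.}

Fix $k$ and write $N=N_k$. A \textit{datum} $(a,t)$ consists of rational numbers $a_1\geq\cdots\geq a_N$ and $t\leq a_1$. We put $\varphi(a,t)=t+\log\big(\frac1N\sum\exp(-a_i)\big)$ and
$$\Pi=\Big\{p\in\mathbb R_{\geq0}^N\ \Big|\ \sum p_i=1,\ \sum p_ia_i\geq t\Big\}.$$
Fix an integer $M>0$ such that $M\Pi$ has integral vertices. For a basis $s$, let $\mathfrak a(s)\subset\cO_E$ be the ideal generated by the monomials $\prod s_i^{Mp_i}$ with $p\in\Pi$ and $Mp$ integral. It depends only on the flag $\langle s_1\rangle\subset\langle s_1,s_2\rangle\subset\cdots$. Let $\cP(s)$ be the pair $(E,\Delta,\mathfrak a(s)^{1/(Mk\ell)})$. A nontrivial valuation $w$ has log discrepancy at most $0$ for $\cP(s)$ exactly when
\begin{equation}\label{nonklt}
\min_{p\in\Pi}\sum_ip_i\frac{w(s_i)}{k\ell}\geq A(w).
\end{equation}
We need two observations.

(a) \textit{If a nontrivial $w\in\cV_x$ satisfies (\ref{nonklt}), then $\Phi_k(s,w/\xi)\leq\varphi(a,t)$ for some $\xi>0$.} Indeed, linear programming duality gives $\xi\geq0$ such that $w(s_i)/(k\ell)\geq A(w)+\xi(a_i-t)$ for all $i$. Some $s_i$ does not vanish at $x$, and then $w(s_i)=0<A(w)$. So $\xi>0$, and the claim follows on dividing by $\xi$.

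(b) \textit{Let $w$ have rational weights and assume $\Phi_k(s,w)<0$. After reordering $s$, the numbers $a_i=w(s_i)/(k\ell)$ and $t=A(w)$ form a datum, $\varphi(a,t)=\Phi_k(s,w)$, and $w$ satisfies (\ref{nonklt}).} This is clear from the definitions.

\medskip
\textit{Step 3. Let $V\ni x$ be a subvariety and let $z\in V$ be very general. Then $\Phi_k(s,w)\geq\Psi_k$ for all bases $s$ and all $w\in\cV_z$.}

For a datum $(a,t)$, let $T(a,t)\subset U$ be the set of points over which $\cP(s)$ fails to be klt for some $s$. It is closed, because log canonical thresholds are lower semicontinuous in families, and $f$ and the flag variety are proper. There are countably many data. So we may assume that every $T(a,t)$ which contains $z$ contains $V\cap U$.

By continuity we may assume that $w$ has rational weights, and we may also assume $\Phi_k(s,w)<0$. For the datum given by (b) we have $z\in T(a,t)$, hence $x\in T(a,t)$. By (a), $\Psi_k\leq\varphi(a,t)=\Phi_k(s,w)$.

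\medskip
\textit{Step 4. For some $k$, every minimizer $(s,v)$ of $\Phi_k$ has $\dim Z(v)\leq r$.}

We begin with a uniform bound for Hilbert functions. For $1\leq j\leq d$, put $\delta_j=(\ell(d+1))^j+1$. Set
$$\lambda=\min_j\delta_j^{1/j}>\ell(d+1),\qquad m_0=\max_j\delta_j.$$
A subvariety $V\ni x$ of dimension $j>r$ has $H$-degree at least $\delta_j$, and projects birationally onto a hypersurface of the same degree in $\mathbb P^{j+1}$. So the rank $h_V(m)$ of the restriction of $R_m$ to $V$ satisfies
\begin{equation}\label{hilbert}
h_V(m+m_0)\geq\sum_{i=0}^{\delta_j-1}\binom{m+m_0-i+j}{j}\geq\frac{(\lambda m)^j}{j!}\qquad(m\geq0).
\end{equation}

Suppose now that $v$ occurs in a minimizer of $\Phi_k$ and that $V=Z(v)$ has dimension $j>r$. On some log resolution of $(E,\Delta)$, the valuation $v$ is monomial along a stratum $S$, with a vector $c$ of positive weights. For the trivial valuation, $S$ is the whole variety. Let $y\in S$ be very general and let $z\in V$ be its image. Choose coordinates $(u,u',u'')$ at $y$ such that:
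\begin{itemize}
\item $u$ consists of the equations of the divisors which cut out $S$;
\item $u'_i=\sigma_i/\sigma_0$ for $1\leq i\leq j$, where $\sigma_0,\ldots,\sigma_j\in R_1$, $\sigma_0(z)\neq0$, and these ratios restrict to coordinates of $V$ at $z$.
\end{itemize}

Order the exponents $(\alpha,\beta,\gamma)$ of the monomials in $(u,u',u'')$ first by $c\cdot\alpha$, then by $|\beta|=\sum\beta_i$, and then lexicographically. Let $\Gamma_h$ be the set of lowest exponents of the functions $\sigma/\sigma_0^h$, for $0\neq\sigma\in R_h$. Then $|\Gamma_h|=N_h$ and $\Gamma_h+\Gamma_{h'}\subset\Gamma_{h+h'}$. A section with lowest exponent $(\alpha,\beta,\gamma)$ has $v$-value $c\cdot\alpha$. Put
$$\omega(\alpha)=\exp\Big(-\frac{c\cdot\alpha}{k\ell}\Big),\qquad P_h=\sum_{\Gamma_h}\omega(\alpha).$$
A basis $s$ of $R_k$ with distinct lowest exponents is compatible with the filtration defined by $v$. It therefore minimizes $\Phi_k(\cdot,v)$, and $P_k=N_k\exp(\Psi_k-A(v))$. For $1\leq h\leq k$, the definition of $\Psi_h$, applied to $\frac hkv$, gives $P_h\geq N_h\exp(\Psi_h-\frac hkA(v))$. Hence
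\begin{equation}\label{ratio}
\frac{P_h}{P_k}\geq\frac{N_h}{N_k}\exp(\Psi_h-\Psi_k).
\end{equation}

Let $w_\varepsilon\in\cV_z$ be the monomial valuation with weights $c$ on $u$, $\varepsilon$ on each $u'_i$, and $0$ on $u''$. Then $A(w_\varepsilon)=A(v)+j\varepsilon$. For small $\varepsilon>0$, its values on the basis $s$ are the numbers $c\cdot\alpha+\varepsilon|\beta|$ with $(\alpha,\beta,\gamma)\in\Gamma_k$. By Step 3, $\Phi_k(s,w_\varepsilon)\geq\Phi_k(s,v)$. Taking the derivative at $\varepsilon=0$, we get
\begin{equation}\label{variation}
\sum_{\Gamma_k}|\beta|\,\omega(\alpha)\leq jk\ell P_k.
\end{equation}

We now bound the left side from below. Fix $(\alpha,\gamma)$ and set
$$Q_h=\{\beta\mid(\alpha,\beta,\gamma)\in\Gamma_h\},\quad B_h=\{\beta\mid(0,\beta,0)\in\Gamma_h\},\quad q=(j!\,|Q_k|)^{1/j}.$$
The lowest exponent of a section which does not vanish on $V$ is $(0,\beta,0)$, where $\beta$ is the lowest exponent of its restriction to $V$. So $|B_h|\geq h_V(h)$ and $\{0,1\}^j\subset B_d$.

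Put $m_1=m_0+d$. For $m\geq0$ and $h=k-m_1-m\geq1$, we have $Q_k\supset Q_h+B_{m+m_0}+\{0,1\}^j$. If $Q_h\neq\emptyset$, apply the Brunn--Minkowski inequality to $Q_h+[0,1]^j$ and $B_{m+m_0}+[0,1]^j$. It gives $|Q_k|^{1/j}\geq|Q_h|^{1/j}+|B_{m+m_0}|^{1/j}$. By (\ref{hilbert}), in all cases $j!\,|Q_h|\leq\max(q-\lambda m,0)^j$. Summing over $m$ yields
$$\sum_{h=1}^{k-m_1}|Q_h|\leq|Q_k|\Big(1+\frac q{\lambda(j+1)}\Big).$$
Among the subsets of $\mathbb R^j_{\geq0}$ of given volume, the integral of the sum of the coordinates is smallest on a standard simplex. Applied to $Q_k+[0,1]^j$, this gives $\sum_{Q_k}(|\beta|+j)\geq\frac j{j+1}q|Q_k|$. Thus
$$j\lambda\sum_{h=1}^{k-m_1}|Q_h|\leq j(\lambda+1)|Q_k|+\sum_{Q_k}|\beta|.$$
Multiply by $\omega(\alpha)$ and sum over $(\alpha,\gamma)$. By (\ref{ratio}) and (\ref{variation}),
\begin{equation}\label{final}
\frac\lambda k\sum_{h=1}^{k-m_1}\frac{N_h}{N_k}\exp(\Psi_h-\Psi_k)\leq\ell+\frac{\lambda+1}k.
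\end{equation}

This inequality no longer involves $v$. Let $k\to\infty$ along a sequence on which $\Psi_k$ tends to $\liminf_h\Psi_h$, which is finite by Step 1. The lower limit of the left side is at least $\lambda\int_0^1\theta^d\,d\theta=\lambda/(d+1)>\ell$. So (\ref{final}) fails for some $k$, and this $k$ has the required property.

\medskip
\textit{Step 5. Conclusion.}

Take $k$ as in Step 4 and a minimizer $(s,v)$. On the resolution attached to $s$ in Step 1, consider the strata whose images contain $x$ and have dimension greater than $r$. Let $\Psi'\leq0$ be the minimum of $\Phi_k(s,\cdot)$ on their closed cones. Then $\Psi'>\Psi_k$ by Step 4. By retraction, $\Phi_k(s,w)\geq\Psi'$ for all $w\in\cV_x$ with $\dim Z(w)>r$.

Perturb the weights of $v$ so that they become rational and $\Phi_k(s,v)<\Psi'$. For the datum given by (b), the pair $\cP(s)$ is not klt over $x$. By (a), every nontrivial $w\in\cV_x$ which satisfies (\ref{nonklt}) has $\dim Z(w)\leq r$. Finally, take two general members of the linear system spanned by the monomials defining $\mathfrak a(s)$, and let $G$ be their sum divided by $2Mk\ell$. Then $G\sim_\Q L$, and $(E,\Delta+f^*G)$ has the same non-klt locus as $\cP(s)$.
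\end{proof}

\section{The proof of the main result}

\begin{prop}\label{trace}
Assume that $X$ has large algebraic fundamental group, and let $L$ be an ample divisor. Let $p$ be an integer such that $p>\tau_0(L,x)$ for every $x\in X$. Then $2K_X+mL$ is very ample for all $m\geq2p$.
\end{prop}

\begin{proof}
We first construct sections on a cover. Let $D\sim_\Q tL$ be effective with $t<p$, and put $\Sigma=\Nklt(X,D)$. Let $\pi:Y\to X$ be a finite \'etale cover on which all Seshadri constants of $\pi^*L$ exceed $(n+1)/(p-t)$. Let $y\in Y$ be such that $\pi(y)$ is isolated in $\Sigma$ or lies outside $\Sigma$. We claim:
\begin{itemize}
\item[$(*)$] for $p'\geq p$, every $1$-jet at $y$ comes from a section of $\pi^*(K_X+p'L)$ which vanishes on $\pi^{-1}(\Sigma)\setminus\{y\}$.
\end{itemize}

Let $\mu$ be the blow-up of $y$, with exceptional divisor $F$. For some rational $c<p-t$, the divisor $c\mu^*\pi^*L-(n+1)F$ is ample. Pushing forward a general member of a large multiple and dividing, we get an effective $G\sim_\Q c\pi^*L$ with $\mult_yG=n+1$. The ideal $\cJ=\cJ(\pi^*D+G)$ is contained in $\mathfrak m_y^2$. Away from $y$ it equals $\cJ(\pi^*D)$, by Bertini's theorem. Its zero locus is therefore $\pi^{-1}(\Sigma)\cup\{y\}$, in which $y$ is isolated. Since $K_Y=\pi^*K_X$, Nadel vanishing gives $H^1(Y,\cO_Y(\pi^*(K_X+p'L))\otimes\cJ)=0$. This proves $(*)$.

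Write $m=p+p'$ with $p'\geq p$. If $s$ and $s'$ are sections of $\pi^*(K_X+pL)$ and $\pi^*(K_X+p'L)$, the trace $\Tr(ss')$ is a section of $2K_X+mL$. Locally it is the sum of the restrictions of $ss'$ to the sheets of $\pi$.

Let $x_1\neq x_2$ be points of $X$. Choose effective divisors $D_i\sim_\Q t_iL$ with $t_i<p$ such that $x_i$ is an isolated point of $\Sigma_i=\Nklt(X,D_i)$. By Theorem \ref{seshadri}, there is one cover $\pi$ for which $(*)$ holds with both $D_1$ and $D_2$. Fix points $y_i\in\pi^{-1}(x_i)$.

Apply $(*)$ twice to $(D_1,y_1)$. Both $s$ and $s'$ vanish at the other points of $\pi^{-1}(x_1)$, so $ss'$ vanishes there to order two. The $1$-jet of $\Tr(ss')$ at $x_1$ is thus the $1$-jet of $ss'$ at $y_1$, which is arbitrary. Hence $2K_X+mL$ generates $1$-jets at $x_1$.

If $x_2\in\Sigma_1$, all these traces vanish at $x_2$, so they separate $x_1$ from $x_2$. If $x_2\notin\Sigma_1$, take $s$ from $(*)$ for $(D_1,y_2)$ and $s'$ from $(*)$ for $(D_2,y_2)$, both nonzero at $y_2$. Then $s$ vanishes on $\pi^{-1}(x_1)$ and $s'$ vanishes on $\pi^{-1}(x_2)\setminus\{y_2\}$. So $\Tr(ss')$ vanishes at $x_1$ but not at $x_2$.
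\end{proof}

It remains to bound $\tau_0$. The next lemma needs no assumption on the fundamental group.

\begin{lemm}\label{cut}
Let $L$ be ample, $x\in X$, $a>0$ and $0\leq r<d\leq n$. Assume that $L^j\cdot V\geq a^j$ for every subvariety $V\ni x$ of dimension $j$ with $r<j\leq d$. Then
$$\tau_r(L,x)\leq\tau_d(L,x)+\frac{d+1}a.$$
\end{lemm}

\begin{proof}
Fix a rational number $c>(d+1)/a$. If $d=n$, apply Proposition \ref{variational} to $E=Z=X$, $\Delta=0$ and $cL$.

Assume $d<n$, and let $t>\tau_d(L,x)$ be rational. By scaling and Theorem \ref{tie}(1), there is an effective $D\sim_\Q tL$ which is lc on a neighborhood $X^0$ of $x$ and has a single lc place $E$ there, whose center $Z\ni x$ has dimension at most $d$. We may assume that $\dim Z>r$.

By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $\mu:X'\to X^0$ which extracts only $E$; it is the identity if $Z$ is a divisor. Since $X^0$ is smooth, $\mu^{-1}(Z)=E$ and $\mu$ is an isomorphism elsewhere. Write $\mu^*(K_X+D)=K_{X'}+E+D'$. The pair $(X',E+D')$ is plt, so adjunction gives a klt pair $(E,\Delta)$ with a projective morphism $f:E\to Z\cap X^0$.

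Proposition \ref{variational} provides $G_Z\sim_\Q cL|_Z$ such that
$$T=f(\Nklt(E,\Delta+f^*G_Z))$$
contains $x$ and has dimension at most $r$ at $x$. Multiply $G_Z$ and $c$ by a rational number slightly larger than $1$. This does not change $T$, and the pair is now not lc over $x$.

Let $m$ be large and divisible. By Serre's theorems, $mG_Z$ is the restriction of a member of $|mcL|$, and such members have no base point outside $Z$. Let $mG$ be a general one. Then $(X,D+G)$ is klt on $X^0\setminus Z$. By adjunction it is not lc at $x$. By inversion of adjunction \cite[Theorem 5.50]{KM}, $E$ is its only non-klt place over $X^0\setminus T$.

For small $\varepsilon>0$, the non-klt locus of $(1-\varepsilon)D+G$ in $X^0$ therefore contains $x$ and is contained in $T$. So $\tau_r(L,x)\leq t+c$.
\end{proof}

With $r=0$, $d=n$ and $a=1$, we get $\tau_0(L,x)\leq n+1$ for every ample Cartier divisor $L$. Proposition \ref{trace} with $p=n+2$ now proves Theorem \ref{main}(1), and also the bound $2n+6$ in Theorem \ref{main}(2).

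For $L=K_X$ we can use the covers a second time, to show that lc centers have large degree. The following is an inequality of Clifford--Severi type; compare \cite{P} and \cite{B}, where the Albanese dimension is maximal.

\begin{lemm}\label{volume}
Assume that $X$ has large algebraic fundamental group and that $K_X$ is ample. Let $D\sim_\Q tK_X$ be effective, and assume that $(X,D)$ is lc at $x$, with minimal center $Z$ of dimension $d\geq1$. Then
$$(t+2)^d\,K_X^d\cdot Z\geq d!.$$
\end{lemm}

\begin{proof}
Let $Z'\to Z$ be a resolution and let $H$ be the pull-back of $K_X$ to $Z'$. Fix a rational number $0<\delta<1$. Pushing sections forward to $Z^\nu$ and using Theorem \ref{tie}(2), we get
$$\vol(K_{Z'}+(1+\delta)H)\leq(t+2+2\delta)^d\,K_X^d\cdot Z.$$
This also holds trivially if $Z=X$. It suffices to show that the left side is at least $d!$.

By Theorem \ref{seshadri}, choose $\pi:Y\to X$ on which all Seshadri constants of $\pi^*K_X$ exceed $d/\delta$. Let $Z''$ be a component of $Z'\times_XY$, of degree $\rho$ over $Z'$, and write $H$ also for the pull-back to $Z''$. At a general point $y$, the morphism $Z''\to Y$ is an immersion. Hence $kH$ generates jets of order $kd/\delta$ at $y$ for large divisible $k$, and $\epsilon(H;y)>d$. In particular, $K_{Z''}+H$ has a nonzero section. By Kawamata--Viehweg vanishing and Riemann--Roch,
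$$h^0(Z'',K_{Z''}+H)=\rho\,\chi(Z',K_{Z'}+H).$$
This number is therefore at least $\rho$.

Consider Newton--Okounkov bodies for the graded lexicographic valuation at $y$. They are unimodular images of the infinitesimal bodies of \cite{LM}. By the generation of jets, the body of $\delta H$ contains the standard simplex of size $d$, hence the cube $[0,1]^d$. The sections of $K_{Z''}+H$ have at least $\rho$ distinct integral values. So the body of $K_{Z''}+(1+\delta)H$ contains $\rho$ unit cubes with disjoint interiors, and this divisor has volume at least $d!\,\rho$. Dividing by $\rho$ finishes the proof.
\end{proof}

\begin{prop}\label{sublinear}
Assume that $X$ has large algebraic fundamental group, that $n\geq2$ and that $K_X$ is ample. Then, for every $x\in X$,
$$\tau_0(K_X,x)\leq\frac{4n}{\sqrt{\log n}}+2\sqrt n-1.$$
\end{prop}

\begin{proof}
Put $\eta=4/\sqrt{\log n}$. Starting from $D_0=0$, we construct effective divisors $D_i\sim_\Q t_iK_X$ which are lc at $x$ and have strictly decreasing minimal centers $Z_i$. Write $b_i=b_x(D_i)$.

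Suppose that $d=\dim Z_i>\eta n$. We have $d!\geq(d/e)^d$, and $\mult_xZ_i\leq\binom nd\leq(en/d)^d$ by Theorem \ref{helmke}(1). So Lemma \ref{volume} gives
$$\Big(\frac{K_X^d\cdot Z_i}{\mult_xZ_i}\Big)^{1/d}\geq\frac{d^2}{e^2n(t_i+2)}>\frac{\eta^2n}{8(t_i+2)}.$$
Theorem \ref{helmke}(2) then provides $D_{i+1}$ with
$$\frac{t_{i+1}+2}{t_i+2}\leq1+\frac{8(b_i-b_{i+1})}{\eta^2n}\leq\exp\Big(\frac{8(b_i-b_{i+1})}{\eta^2n}\Big).$$
The process stops at a center of dimension $d\leq\eta n$. Since $b_0=n$ and all $b_i\geq0$, the last value $t$ satisfies $t+2\leq2\exp(8/\eta^2)=2\sqrt n$. Thus $\tau_d(K_X,x)\leq2\sqrt n-2$ by Theorem \ref{tie}(1). If $d>0$, Lemma \ref{cut} with $a=1$ adds at most $\eta n+1$.
\end{proof}

Let $\tau$ be the bound in Proposition \ref{sublinear}. By Proposition \ref{trace} with $L=K_X$ and $p=\lfloor\tau\rfloor+1$, the divisor $mK_X$ is very ample for $m\geq2\tau+4$. This completes the proof of Theorem \ref{main}(2).

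\begin{qu}
Is there an absolute constant $m$ such that $mK_X$ is very ample for every canonically polarized manifold with large algebraic fundamental group?
\end{qu}

By Proposition \ref{trace}, an absolute bound for $\tau_0(K_X,x)$ would be enough. We obtain one for ball quotients in the next section.

\section{A geometric application}

The following statement contains Theorem \ref{main}(3).

\begin{prop}\label{ball}
Let $\Gamma\subset\mathrm{PU}(n,1)$ be a torsion-free cocompact lattice, with $n\geq2$, and let $X=\Gamma\backslash\mathbb B^n$. Then $mK_X$ is very ample for all $m\geq12$. It is very ample for $m\geq8$ if $n$ exceeds an absolute constant, and for $m\geq6$ if $K_X\equiv(n+1)L$ for a Cartier divisor $L$.
\end{prop}

\begin{proof}
The group $\Gamma$ is finitely generated and linear, hence residually finite, and the ball is Stein. So $X$ has large algebraic fundamental group. Moreover, $K_X$ is ample. Fix $x\in X$ and write $\tau_r=\tau_r(K_X,x)$ and $N=n+1$. By Proposition \ref{trace}, it suffices to show that $\tau_0<5$, $\tau_0<3$ and $\tau_0<2$ in the three cases.

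The Bergman metric has constant holomorphic sectional curvature. Hence $c(\Omega_X)=(1+K_X/N)^N$ in $H^*(X,\Q)$ (see \cite{KO}). The sum of the $d$-th powers of the Chern roots of $\Omega_X$ is therefore $K_X^d/N^{d-1}$. By Newton's formulas, this class is a polynomial in the Chern classes with integer coefficients. Its degree on a subvariety $V$ of dimension $d\geq1$ is thus a positive integer, so
\begin{equation}\label{degree}
K_X^d\cdot V\geq N^{d-1}.
\end{equation}

Let $2\leq j\leq n$. We apply Lemma \ref{cut} twice, first with $a=N^{1-1/j}$ and then, if $j>2$, with $a=\sqrt N$. By (\ref{degree}), we get
$$\tau_{j-1}\leq N^{1/j},\qquad\tau_1\leq\tau_{j-1}+\frac j{\sqrt N}.$$
If a minimal center is a curve, it is smooth at $x$ and $b_x\leq1$, by Theorem \ref{helmke}(1). Theorem \ref{helmke}(2) then applies with any $\alpha<1$. Together with Theorem \ref{tie}(1), this gives $\tau_0\leq\tau_1+1$. Hence
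$$\tau_0\leq N^{1/j}+\frac j{\sqrt N}+1.$$

For $j=\lceil\sqrt N\rceil$, we have $N^{1/j}\leq N^{1/\sqrt N}\leq e^{2/e}<2.1$ and $j/\sqrt N<1+1/\sqrt3<1.6$. So $\tau_0<5$. For $j=\lceil N^{1/4}\rceil$, the bound tends to $2$ as $n\to\infty$, so $\tau_0<3$ for large $n$. Finally, if $K_X\equiv NL$ with $L$ Cartier, then $K_X^d\cdot V\geq N^d$ for all $V$, and Lemma \ref{cut} gives $\tau_0\leq1$.
\end{proof}

\end{document}
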